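\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\kk}{\Bbbk}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bX}{\mathbf{X}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\at}{at}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\im}{im}

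\begin{document}

\title[Loewy lengths in tensor products]{Loewy lengths in tensor products of irreducible representations of the General Linear Supergroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a direct summand of any tensor product of irreducible $GL(m|n)$-representations has Loewy length $2d+1$, where $d+1$ is the size of the largest Jordan block of the quadratic Casimir operator on the summand. The number $d$ also decides whether an indecomposable summand is irreducible or projective. This extends Heidersdorf's theorem on mixed tensors to arbitrary irreducible factors. It rests on the fact that the monodromy filtration of the Casimir operator has semisimple layers. As an application we decompose these tensor products in all singly atypical blocks. The formula for the Loewy length is also proved for $OSp(m|2n)$.
\end{abstract}

\maketitle

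\section{Introduction}

This article is about the direct summands of a tensor product $L_1\otimes\dots\otimes L_p$ of arbitrary irreducible representations of $GL(m|n)$, $m\geq n\geq 1$, over an algebraically closed field $\kk$ of characteristic zero. For an ordinary algebraic group such a product is semisimple by Chevalley's theorem. For $GL(m|n)$ it usually is not. We prove that the failure of semisimplicity is measured exactly by one operator, the quadratic Casimir element.

The best understood case is the one where every factor is the standard representation $V$ or its dual. The indecomposable summands are then the mixed tensors $R(\lambda)$, indexed by certain bipartitions \cite{CW,BS5}. Using the work of Brundan and Stroppel, Heidersdorf \cite[Theorem 1.1]{Hei} proved that $R(\lambda)$ has Loewy length $2d(\lambda)+1$, that it is irreducible exactly when $d(\lambda)=0$, and that it is projective exactly when $k(\lambda)=d(\lambda)+\rk(\lambda)$ equals $n$. Here $d(\lambda)$ counts the caps in a diagram attached to $\lambda$, and $n-\rk(\lambda)$ is the atypicality of $R(\lambda)$. Heidersdorf, Nehme and Stroppel \cite{HNS} obtained the corresponding Loewy length formula for the tensor powers of the standard representation of $OSp(m|2n)$.

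These results come from projective functors for Khovanov algebras \cite{BS2,BS4}. That method allows one arbitrary irreducible factor, but the other factors have to be mixed tensors up to a Berezin twist. Less is known when several factors are arbitrary. There are explicit decompositions for $\mathfrak{psl}(2|2)$ \cite{GQS} and for a family which includes the maximal atypical representations of $GL(2|2)$ \cite{HW2}. There is also a general theory modulo summands of superdimension zero \cite{HW3}, which describes multiplicities and superdimensions of the remaining summands. We are not aware of an earlier result which gives the Loewy length of a general summand, or even its parity.

\subsection{Main results}
Let $N$ be the nilpotent part of the Casimir operator on a representation $M\neq0$. We write $d(M)$ for the largest integer $d$ with $N^d\neq 0$, and $\gr M=\bigoplus_i\gr_iM$ for the graded object of the monodromy filtration of $N$ (section \ref{sec:filtration}). If $M$ is indecomposable of atypicality $\at(M)$, we put
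\[ \rk(M)=n-\at(M),\qquad k(M)=d(M)+\rk(M). \]

\begin{thm}\label{thm:main} (see \ref{thm:layers}, \ref{thm:loewy}, \ref{thm:projective})
Let $M\neq0$ be a direct summand of a tensor product of finitely many irreducible representations of $GL(m|n)$.
\begin{enumerate}
\item Every layer $\gr_iM$ is semisimple.
\item The Loewy length of $M$ is $2d(M)+1$. In particular $M$ is semisimple if and only if the Casimir operator is diagonalisable on $M$.
\item Suppose that $M$ is indecomposable. Then $k(M)\leq n$. The module $M$ is irreducible if and only if $d(M)=0$, and it is projective if and only if $k(M)=n$.
\end{enumerate}
\end{thm}

For $M=R(\lambda)$ the invariants $d(M)$ and $k(M)$ are $d(\lambda)$ and $k(\lambda)$ (remark \ref{rem:mixed}). So the Loewy length formula and the two criteria of \cite{Hei} hold without any condition on the irreducible factors. The theorem applies for instance to all Schur functors of an irreducible representation. Unlike mixed tensors, the summands in question need not have an irreducible socle (example \ref{ex:gl22}).

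In \cite{Hei} the product of two irreducible $GL(m|1)$-representations is decomposed. For $GL(m|1)$ all blocks have atypicality at most one, and we can now treat the blocks of atypicality one for all $m$ and $n$.

\begin{thm}\label{thm:intro-singly} (see \ref{thm:singly})
Every singly atypical indecomposable summand of $L_1\otimes\dots\otimes L_p$ is irreducible or projective. The multiplicities of these summands are given by a closed formula in composition multiplicities of $L_1\otimes\dots\otimes L_p$ and of its image under the Duflo--Serganova functor.
\end{thm}

Our arguments for the first two parts of theorem \ref{thm:main} make no use of Khovanov algebras, and they also extend the Loewy length formula of \cite{HNS}.

\begin{thm}\label{thm:intro-osp} (see section \ref{sec:osp})
Parts (1) and (2) of theorem \ref{thm:main} hold for $OSp(m|2n)$, for all $m,n\geq1$.
\end{thm}

The proof uses the Knizhnik--Zamolodchikov (KZ) connection on the multiplicity space of a typical module in a tensor product. If all factors are $V$ or $V^\vee$, its monodromy is irreducible by invariant theory. When several points of the configuration collide, the corresponding factors are replaced by their tensor product. By Kashiwara's conjecture on nearby cycles, which is a theorem, the monodromy is again semisimple after passing to $\gr$ (section \ref{sec:kz}). Repeated collisions produce all irreducible modules and then all their tensor products. Additional points labelled by $V$ and $V^\vee$ translate semisimplicity of the monodromy back into semisimplicity of representations (section \ref{sec:layers}).

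Several ideas here have a history. Tensor products are realised by nearby cycles in the theory of factorizable sheaves \cite{BFS} and, for quantum supergroups, in the Gaiotto equivalences \cite{BFT,TY}. We do not use these equivalences. Nearby cycles of KZ local systems of simple Lie algebras are studied in \cite{BFM}. The use of a monodromy filtration to produce semisimple layers goes back to Gabber and to Beilinson and Bernstein \cite{BB}. Testing a module against a typical module tensored with powers of $V$ is an idea of Brundan and Stroppel \cite{BS4}.

\section{The category $\calR$}\label{sec:repr}

\textit{Representations.} Put $G=GL(m|n)$ and $\g=\mathfrak{gl}(m|n)$. As in \cite{Hei}, $\calR$ is the category of finite dimensional algebraic representations on which $\mathrm{diag}(1_m,-1_n)$ acts as the parity operator, with even morphisms. It is closed under tensor products and duals. Every irreducible representation lies in $\calR$ after a parity shift, so it is enough to work in $\calR$. The irreducible module of highest weight $\lambda$ for the standard Borel subgroup is $L(\lambda)$, its projective cover is $P(\lambda)$, and the Kac module is $K(\lambda)$. We abbreviate $V^{r,s}=V^{\otimes r}\otimes(V^\vee)^{\otimes s}$.

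\textit{Weight diagrams.} Following \cite{BS4}, attach to $\lambda$ the sets $\{\lambda_i-i+1\}_{1\leq i\leq m}$ and $\{j-m-\lambda_{m+j}\}_{1\leq j\leq n}$. An integer is labelled $\vee$ if it lies in both sets, $\times$ if only in the first, $\circ$ if only in the second, and $\wedge$ otherwise. The atypicality $\at(\lambda)$ is the number of $\vee$'s. The blocks of $\calR$ are determined by the positions of the $\times$'s and $\circ$'s.

\textit{Known facts.} We use the following results.
\begin{itemize}
\item[(R1)] $\calR$ has enough projectives. They coincide with the injectives and form a tensor ideal \cite{Se1}. Typical irreducible modules are projective \cite{Kac}.
\item[(R2)] The spaces $\Hom(V^{r,s},V^{r',s'})$ are spanned by walled Brauer diagrams, that is, by composites of permutations, evaluations and coevaluations \cite{CW,BS5}.
\item[(R3)] Every indecomposable projective module is a summand of some $V^{r,s}$ \cite[Theorem 1.1]{Hei}. Hence every irreducible module is a quotient of some $V^{r,s}$. Note that $V^{r,s}$ is a quotient of $V^{r+1,s+1}$.
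\item[(R4)] $P(\lambda)$ has Loewy length $2\at(\lambda)+1$ \cite{BS4}, \cite[Section 5]{Hei}.
\end{itemize}
Fact (R4) is not needed for parts (1) and (2) of theorem \ref{thm:main}.

\textit{The Casimir element.} In terms of the matrix units $E_{ab}$ put
\[ \Omega=\sum_{a,b}(-1)^{|b|}E_{ab}\otimes E_{ba}\in\g\otimes\g,\qquad C=\sum_{a,b}(-1)^{|b|}E_{ab}E_{ba}\in U(\g). \]
Both are $G$-invariant, and $\Delta(C)=C\otimes1+1\otimes C+2\Omega$. On a tensor product we write $\Omega_{ij}$ for $\Omega$ acting in the factors $i$ and $j$, and $C_i$ for $C$ acting in the factor $i$. On $V\otimes V$ and on $V^\vee\otimes V^\vee$ the tensor $\Omega$ acts as the flip. On $V\otimes V^\vee$ it acts as minus the contraction. So by (R2)
\begin{equation}\label{eq:generated}
\text{the algebra }\End(V^{r,s})\text{ is generated by the }\Omega_{ij}.
\end{equation}
A $G$-invariant vector $v$ in a tensor product is killed by the diagonal action of $\g$. Therefore, for every $i$,
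\begin{equation}\label{eq:ward}
\Bigl(C_i+\sum_{j\neq i}\Omega_{ij}\Bigr)v=0 .
\end{equation}

\section{The Casimir filtration}\label{sec:filtration}

Let $N$ be a nilpotent endomorphism of an object $M$ of an abelian category. By \cite[1.6]{De2} there is a unique finite increasing filtration $W$ of $M$ such that $NW_i\subset W_{i-2}$ for all $i$ and $N^i:\gr_iM\to\gr_{-i}M$ is an isomorphism for all $i\geq0$. This is the \textit{monodromy filtration}. By uniqueness it is compatible with direct sums and exact functors, and it does not change if $N$ is rescaled. If $N^d\neq0=N^{d+1}$, then
\begin{equation}\label{eq:range}
W_d=M,\qquad W_{-d}=N^dM,\qquad W_{-d-1}=0 .
\end{equation}

For $M\in\calR$ let $N$ be the nilpotent part in the Jordan decomposition of the action of $C$. It is a polynomial in this action, and it commutes with all morphisms in $\calR$. From now on $\gr M$ and $d(M)$ refer to this $N$. One half of the Loewy length formula is elementary and holds for every module.

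\begin{lem}\label{lem:ext}
$\Ext^1_\calR(L,L)=0$ for every irreducible $L$.
\end{lem}

\begin{proof}
Let $0\to L\to E\to L\to0$ be exact, with $L=L(\lambda)$. The weight space $E_\lambda$ is killed by all positive root vectors. A vector in $E_\lambda\setminus L_\lambda$ generates a submodule whose $\lambda$-weight space is the line through that vector. This submodule does not contain $L$, so it splits the sequence.
\end{proof}

\begin{lem}\label{lem:lower}
For $M\in\calR$ we have $N^jM\subset\rad^{2j}M$ for all $j\geq0$. Hence the Loewy length of $M\neq0$ is at least $2d(M)+1$.
\end{lem}

\begin{proof}
By induction it suffices to prove $NM\subset\rad^2M$ for all $M$. Since $M$ is a quotient of a projective module, we may assume $M=P(\lambda)$. As $N$ is nilpotent, $NM\subset\rad M$. The image of $NM$ in $\rad M/\rad^2M$ is a semisimple quotient of $P(\lambda)$, so it is $0$ or $L(\lambda)$. Lemma \ref{lem:ext} excludes the second case.
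\end{proof}

\section{Collisions in KZ modules}\label{sec:kz}

This section does not involve supergroups. A \textit{KZ module} on a finite set $I$ is a finite dimensional $\kk$-vector space $H$ with operators $\Omega_{ij}=\Omega_{ji}$, for $i\neq j$ in $I$, such that
\[ [\Omega_{ij},\Omega_{ab}]=0,\qquad [\Omega_{ij},\Omega_{ia}+\Omega_{ja}]=0 \]
whenever the indices are distinct. We call $H$ \textit{semisimple} if it is a semisimple module for the unital algebra generated by the $\Omega_{ij}$. The relations imply that the closed form $\omega=\sum_{\{i,j\}}\Omega_{ij}\,d\log(z_i-z_j)$ satisfies $\omega\wedge\omega=0$.

Let $\emptyset\neq S\subset I$. Put $J=I\setminus S$, $I/S=J\sqcup\{*\}$ and
\[ R=\sum_{\{s,s'\}\subset S}\Omega_{ss'},\qquad \Omega_{*j}=\sum_{s\in S}\Omega_{sj}\quad(j\in J). \]
The operators $\Omega_{*j}$ and $\Omega_{jj'}$ make $H$ a KZ module on $I/S$. They commute with the $\Omega_{ss'}$, and $R$ commutes with all three families. So all three families act on the graded space $\gr_SH$ of the monodromy filtration of the nilpotent part of $R$. In particular $\gr_SH$ is a KZ module on $I/S$.

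\begin{prop}\label{prop:collision}
If $H$ is a semisimple KZ module on $I$, then $\gr_SH$ is a semisimple KZ module on $I/S$.
\end{prop}

The deep input is the following theorem, conjectured by Kashiwara \cite{Kas}. We state it as in \cite[1.2, statement 3]{Dr}. It was proved by Mochizuki \cite{Mo}, building on Sabbah \cite{Sa}. A second proof combines Drinfeld's reduction \cite{Dr} with the work on de Jong's conjecture in \cite{BK,Ga}.

\begin{thm}\label{thm:kashiwara} \cite{Mo}
Let $F$ be a semisimple perverse sheaf of $\C$-vector spaces on a complex algebraic variety and let $f$ be a regular function. Let $T_u$ be the unipotent part of the monodromy of the nearby cycles $\Psi_f(F)$, and let $W$ be the monodromy filtration of $T_u-1$. Then $\gr^W\Psi_f(F)$ is a semisimple perverse sheaf.
\end{thm}

The operators $T_u-1$ and $\log T_u$ define the same filtration. We pass between residues and monodromy by a standard deformation argument.

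\begin{lem}\label{lem:monodromy}
Let $f_1,\dots,f_q$ be pairwise non-proportional irreducible polynomials on a complex affine space, and let $U$ be the complement of their zero sets. Let $A_1,\dots,A_q$ be operators on a finite dimensional complex vector space $H$ such that $\omega=\sum_jA_j\,d\log f_j$ satisfies $\omega\wedge\omega=0$. Let $B$ be the unital algebra generated by the $A_j$. Then for all sufficiently small $h\neq0$ the monodromy operators of $d-h\omega$ on $U$ span $B$. In particular the local system of flat sections is semisimple if and only if $H$ is a semisimple $B$-module.
\end{lem}

\begin{proof}
The transport $T_\gamma(h)$ along a loop $\gamma$ solves a linear differential equation with coefficients in $B$ and initial value $1$. Hence it lies in $B$, is holomorphic in $h$, and equals $1+h\int_\gamma\omega+O(h^2)$. Let $\gamma_j$ be a meridian around $f_j=0$. Then
\[ A_j(h)=\frac{T_{\gamma_j}(h)-1}{2\pi ih} \]
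lies in $B$ and tends to $A_j$ as $h\to0$. Choose words in the $A_j$ which form a basis of $B$. For small $h$ the same words in the $A_j(h)$ still form a basis of $B$, and they lie in the span of the monodromy operators.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:collision}]
The matrices $\Omega_{ij}$ are defined over a finitely generated subfield of $\kk$, which we embed in $\C$. In characteristic zero, field extensions commute with Jordan decompositions, monodromy filtrations and radicals of finite dimensional algebras. So we may assume $\kk=\C$.

\textit{Step 1: coordinates.} Take the affine space with coordinates $t$, $u_s$ $(s\in S)$ and $w_j$ $(j\in I/S)$, and write $y=(u,w)$. Substitute $z_s=w_*+tu_s$ for $s\in S$ and $z_j=w_j$ for $j\in J$. The form $\omega$ becomes
\begin{align*}
\omega=R\,\frac{dt}{t}&+\sum_{\{s,s'\}\subset S}\Omega_{ss'}\,d\log(u_s-u_{s'})+\sum_{s\in S,\,j\in J}\Omega_{sj}\,d\log(w_*+tu_s-w_j)\\
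&+\sum_{\{j,j'\}\subset J}\Omega_{jj'}\,d\log(w_j-w_{j'}).
\end{align*}
Let $Y$ be the open set on which none of the polynomials in the three sums vanishes. Put $D=Y\cap\{t=0\}$ and $U=Y\setminus D$. The coefficients of $\omega$ generate the same algebra as the $\Omega_{ij}$. By lemma \ref{lem:monodromy} the local system $\calL$ defined by $d-h\omega$ on $U$ is semisimple for small $h\neq0$.

On $Y$ we can write $\omega=(R/t+a)\,dt+b$, where $a$ and $b$ are regular and $b$ only involves $dy$. The restriction of $b$ to $D$ is
\[ \omega_D=\sum_{\{s,s'\}\subset S}\Omega_{ss'}\,d\log(u_s-u_{s'})+\sum_{\{i,j\}\subset I/S}\Omega_{ij}\,d\log(w_i-w_j), \]
and $D$ is the complement of the hyperplanes occurring here. Fix $h\neq0$ so small that $\calL$ is semisimple, that lemma \ref{lem:monodromy} applies to $\omega_D$ acting on $\gr_SH$, and that $h\ad R$ has no positive integer eigenvalue.

\textit{Step 2: the nearby cycles.} Consider the equation
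\[ t\,\partial_tg=h[R,g]+h\,t\,a\,g,\qquad g(0,y)=1 . \]
It has a unique solution as a power series in $t$, because $l-h\ad R$ is invertible for all integers $l\geq1$. By the classical theory of regular singular points (see \cite{De1}), the series converges locally uniformly in $y$. So $g$ is holomorphic and invertible on a neighbourhood of $D$ in $Y$.

In the frame given by $g$ the connection is $d-hR\,dt/t-\beta$, where $\beta=\sum_{l\geq0}t^l\beta_l(y)$ only involves $dy$ and $\beta_0=h\omega_D$. Flatness gives $t\,\partial_t\beta=h[R,\beta]$, that is, $(l-h\ad R)\beta_l=0$. Hence $\beta_l=0$ for $l\geq1$. Thus near $D$ our connection is isomorphic to
\[ d-hR\,\frac{dt}{t}-h\omega_D , \]
with $R$ commuting with $\omega_D$. Consequently $\Psi_t(\calL)$ is the local system on $D$ defined by $d-h\omega_D$ on $H$, and its monodromy automorphism is $\exp(\pm2\pi ihR)$. The logarithm of the unipotent part is a nonzero multiple of the nilpotent part of $R$. Therefore $\gr^W\Psi_t(\calL)$ is the local system defined by $d-h\omega_D$ on $\gr_SH$.

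\textit{Step 3: conclusion.} The intermediate extension of $\calL[\dim Y]$ to $Y$ is a semisimple perverse sheaf. Its nearby cycles depend only on its restriction to $U$. By theorem \ref{thm:kashiwara}, $\gr^W\Psi_t(\calL)$ is, up to shift, a semisimple perverse sheaf on the smooth variety $D$. So it is a semisimple local system. By lemma \ref{lem:monodromy} the coefficients of $\omega_D$ generate a semisimple algebra $B$ of operators on $\gr_SH$.

Let $B'$ be the subalgebra generated by the $\Omega_{ss'}$, and $B''$ the one generated by the $\Omega_{ij}$ with $i,j\in I/S$. They commute and generate $B$. Hence $\rad(B'')B'$ is a nilpotent ideal of $B$. It follows that $\rad(B'')=0$, which is the claim.
\end{proof}

\section{Semisimplicity of the layers}\label{sec:layers}

Fix a typical irreducible module $P\in\calR$. For a finite family $\bX=(X_i)_{i\in I}$ of objects of $\calR$ put
\[ H(\bX)=\Hom\Bigl(\one,\ P\otimes\bigotimes_{i\in I}X_i\Bigr)=\Hom\Bigl(P^\vee,\ \bigotimes_{i\in I}X_i\Bigr). \]
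This is exact in each $X_i$, since $P^\vee$ is projective. As $\Omega$ is invariant, the operators $\Omega_{ij}$ with $i,j\in I$ make $H(\bX)$ a KZ module on $I$. The factor $P$ carries the index $0$, which does not belong to $I$.

We call $\bX$ \textit{stable} if $H(\bX')$ is a semisimple KZ module for every family $\bX'$ obtained from $\bX$ by adding finitely many members, possibly none, equal to $V$ or $V^\vee$.

\subsection{Constructing stable families}

\begin{lem}\label{lem:start}
A family whose members are all equal to $V$ or $V^\vee$ is stable.
\end{lem}

\begin{proof}
We must show that $H=\Hom(P^\vee,V^{r,s})$ is a semisimple KZ module for all $r,s$. The module $P^\vee$ is irreducible, projective and injective. Hence $V^{r,s}\simeq(H\otimes P^\vee)\oplus Z$ with $\Hom(P^\vee,Z)=0$, and $\End(V^{r,s})\to\End_\kk(H)$ is onto. By \eqref{eq:generated} the KZ module $H$ is irreducible or zero.
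\end{proof}

\begin{lem}\label{lem:moves}
Let $\bX=(X_i)_{i\in I}$ be stable.
\begin{enumerate}
\item The family remains stable if one member is replaced by a direct summand.
\item Let $\emptyset\neq S\subset I$, and suppose that $X_s$ is irreducible for all $s\in S$. The family remains stable if the members $X_s$, $s\in S$, are replaced by the single member $\gr\bigl(\bigotimes_{s\in S}X_s\bigr)$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1) the new KZ modules are submodules of the old ones.

For (2) put $X_S=\bigotimes_{s\in S}X_s$, and let $\bX'$ be any enlargement of $\bX$ by copies of $V$ and $V^\vee$. Write $\bX''$ for the family of those members of $\bX'$ whose index is not in $S$. On $X_S$ we have
\[ 2\sum_{\{s,s'\}\subset S}\Omega_{ss'}=C-\sum_{s\in S}C_s , \]
and each $C_s$ is a scalar by Schur's lemma. So the nilpotent part of the operator $R$ on $H(\bX')=H(X_S,\bX'')$ is induced by the endomorphism $\frac12N$ of $X_S$. The functor $H(-,\bX'')$ is exact, whence
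\[ \gr_SH(\bX')\simeq H(\gr X_S,\bX''). \]
The operator $\Omega_{*j}$ is $\Omega$ acting on $X_S$ and the factor $j$, and the action of $\Omega$ is natural in both factors. So this is an isomorphism of KZ modules. Now apply proposition \ref{prop:collision}.
\end{proof}

\subsection{Stable modules are semisimple}

The next lemma is a form of higher Schur--Weyl duality. A closely related statement for particular Kac modules is proved in \cite{BS4}.

\begin{lem}\label{lem:end}
Let $X=V^{r,s}$. The algebra $\End(P\otimes X)$ is generated by $1\otimes\End(X)$ and the operators $\Omega_{0i}$, $1\leq i\leq r+s$.
\end{lem}

\begin{proof}
Let $\calE=\End_\kk(X)=X\otimes X^\vee$, regarded as an algebra in $\calR$, and let $G$ act on $U(\g)$ by the adjoint action. Every $\g$-stable subspace of $P$ is stable under the maximal torus and hence graded. So $U(\g)\to\End_\kk(P)$ is onto by Burnside's theorem. We obtain a $G$-equivariant surjection of algebras
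\[ U(\g)\otimes\calE\longrightarrow\End_\kk(P\otimes X). \]
It is already surjective on a finite step of the PBW filtration. The target is projective by (R1), so the map splits in $\calR$. Hence $A=(U(\g)\otimes\calE)^G$ maps onto $\End(P\otimes X)$. Since $U(\g)^G$ acts on $P$ by scalars, it is enough to show that $A$ is generated by $U(\g)^G$, $\End(X)$ and the elements $\Omega_{0i}\in\g\otimes\calE$.

Symmetrisation is an isomorphism of $G$-modules $S(\g)\to U(\g)$. Thus the graded algebra of $A$ for the PBW filtration is $(S(\g)\otimes\calE)^G$, and it suffices to show that this algebra is generated by $S(\g)^G$, $\End(X)$ and the symbols $\xi_i$ of the $\Omega_{0i}$. Use the supertrace form to view $S(\g)$ as the polynomial functions of a generic element $\xi\in\g$. Then $\xi_i$ is the action of $\xi$ on the factor $i$ of $X$.

The module $S^q(\g)$ is a direct summand of $\g^{\otimes q}=(V\otimes V^\vee)^{\otimes q}$. By (R2), $(S^q(\g)\otimes\calE)^G$ is therefore spanned by the images of the matchings between the factors $V$ and the factors $V^\vee$ of $\g^{\otimes q}\otimes X\otimes X^\vee$. Each copy of $\g$ has two legs. So a matching arranges the copies of $\g$ into closed chains and into open chains, and an open chain joins two factors of $X\otimes X^\vee$. The open chains are the strands of a walled Brauer diagram $\Theta\in\End(X)$. A closed chain through $a$ copies of $\g$ contributes $\pm\str(\xi^a)\in S(\g)^G$. An open chain through $a$ copies inserts $\xi^a$ on its strand. Up to sign this is the same as composing with $\xi_i^a$, where $i$ is one end of the strand. Hence the image of the matching has the form
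\[ f\cdot\Bigl(\prod_i\xi_i^{b_i}\Bigr)\,\Theta\,\Bigl(\prod_i\xi_i^{c_i}\Bigr),\qquad f\in S(\g)^G . \qedhere \]
\end{proof}

\begin{prop}\label{prop:detect}
If the family with the single member $M$ is stable, then $M$ is semisimple.
\end{prop}

\begin{proof}
Put $Q=(P\otimes V^{r,s})^\vee$, a projective module. The KZ module of $M$ together with $r$ copies of $V$ and $s$ copies of $V^\vee$ is
\[ H=\Hom(\one,P\otimes V^{r,s}\otimes M)=\Hom(Q,M). \]
Give the factor $M$ the index $\infty$. For $1\leq i\leq r+s$, equation \eqref{eq:ward} shows that on $H$
\[ \Omega_{i\infty}=-\Omega_{0i}-C_i-\sum_{1\leq j\leq r+s,\ j\neq i}\Omega_{ij}, \]
where $C_i$ is a scalar. So the KZ operators generate the same algebra on $H$ as the $\Omega_{0i}$ and the $\Omega_{ij}$ with $1\leq i,j\leq r+s$. By \eqref{eq:generated} and lemma \ref{lem:end}, this algebra is the image of $\End(P\otimes V^{r,s})=\End(Q)^{op}$. Therefore $\Hom(Q,M)$ is a semisimple right $\End(Q)$-module for all $r,s$.

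Suppose that $M$ is not semisimple. Then it has a subquotient $E$ which is a nonsplit extension $0\to L\to E\to L'\to0$ of irreducible modules. We claim that $r,s$ can be chosen such that $\Hom(Q,L)$ and $\Hom(Q,L')$ are both nonzero. We have
\[ \Hom(Q,L)\simeq\Hom(V^{s,r},P\otimes L). \]
Applying (R3) to an irreducible submodule of $P\otimes L$, we see that this space is nonzero for some pair $(r,s)$. It is then nonzero for all $(r+l,s+l)$ with $l\geq0$. The same holds for $L'$. The difference $r-s$ is determined by the action of the scalar matrices in $G$ on $P\otimes L$, respectively on $P\otimes L'$. As $E$ is indecomposable, the scalar matrices act on $L$ and $L'$ by the same character. The claim follows.

For such $r,s$ the module $\Hom(Q,E)$ is semisimple, being a subquotient of $\Hom(Q,M)$, and $\Hom(Q,L)$ is a nonzero proper submodule. Take $f\neq0$ in a complement. The image of $f$ is not contained in $L$, so $f:Q\to E$ is onto. Since $Q$ is projective, $f$ generates $\Hom(Q,E)$ over $\End(Q)$. Then the complement is everything, a contradiction.
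\end{proof}

\subsection{Products of irreducible modules}

\begin{prop}\label{prop:stable}
Every finite family of irreducible modules is stable.
\end{prop}

\begin{proof}
Let $r+s\geq1$. By lemmas \ref{lem:start} and \ref{lem:moves}(2), the family with the single member $\gr V^{r,s}$ is stable. So $\gr V^{r,s}$ is semisimple by proposition \ref{prop:detect}. Hence every composition factor of $V^{r,s}$ is a direct summand of $\gr V^{r,s}$.

Now let $L_1,\dots,L_p$ be irreducible. By (R3) and the previous paragraph, $L_a$ is a direct summand of $\gr V^{r_a,s_a}$ for some $r_a+s_a\geq1$. Start with the family consisting of $p$ groups, where the $a$-th group has $r_a$ copies of $V$ and $s_a$ copies of $V^\vee$. It is stable by lemma \ref{lem:start}. For $a=1,\dots,p$ in turn, use lemma \ref{lem:moves} to replace the $a$-th group first by $\gr V^{r_a,s_a}$ and then by $L_a$.
\end{proof}

\begin{thm}\label{thm:layers}
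If $M$ is a direct summand of a tensor product of irreducible modules, then $\gr M$ is semisimple.
\end{thm}

\begin{proof}
Let $M$ be a summand of $X=L_1\otimes\dots\otimes L_p$. By proposition \ref{prop:stable} and lemma \ref{lem:moves}(2), the family with the single member $\gr X$ is stable. So $\gr X$ is semisimple by proposition \ref{prop:detect}, and $\gr M$ is a direct summand of it.
\end{proof}

\section{Loewy lengths and projective summands}\label{sec:loewy}

Throughout this section $M\neq0$ is a direct summand of a tensor product of irreducible modules, and $d=d(M)$.

\begin{thm}\label{thm:loewy}
$M$ has Loewy length $2d+1$, and $\rad^{2d}M=N^dM$. In particular $M$ is semisimple if and only if $N=0$.
\end{thm}

\begin{proof}
By theorem \ref{thm:layers} and \eqref{eq:range} we have $\rad^jM\subset W_{d-j}$ for all $j\geq0$. Hence $\rad^{2d+1}M=0$ and $\rad^{2d}M\subset N^dM$. Lemma \ref{lem:lower} gives $0\neq N^dM\subset\rad^{2d}M$.
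\end{proof}

\begin{thm}\label{thm:projective}
Suppose that $M$ is indecomposable. Then $d\leq\at(M)$. The module $M$ is irreducible if and only if $d=0$, and it is projective if and only if $d=\at(M)$, that is, $k(M)=n$.
\end{thm}

\begin{proof}
The statement on irreducibility follows from theorem \ref{thm:loewy}. Put $a=\at(M)$. The module $M$ is a quotient of a sum of modules $P(\mu)$ from its own block, and these have Loewy length $2a+1$ by (R4). So theorem \ref{thm:loewy} gives $d\leq a$, with equality if $M$ is projective.

Conversely let $d=a$. Then $\rad^{2a}M\neq0$. So for some $\mu$ in the block there is a map $f:P(\mu)\to M$ which is nonzero on $\rad^{2a}P(\mu)$. This submodule is semisimple and nonzero. As $P(\mu)$ is an indecomposable injective module, it is the irreducible socle of $P(\mu)$. Hence $f$ is injective and therefore splits. Thus $M\simeq P(\mu)$.
\end{proof}

This completes the proof of theorem \ref{thm:main}.

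\begin{remark}\label{rem:mixed}
Comparing theorem \ref{thm:loewy} with the Loewy length $2d(\lambda)+1$ found in \cite{Hei} gives $d(R(\lambda))=d(\lambda)$. Since $\at(R(\lambda))=n-\rk(\lambda)$ by \cite[Section 5]{Hei}, we also get $k(R(\lambda))=k(\lambda)$.
\end{remark}

\begin{cor}
$M$ has a filtration of minimal length with semisimple layers $\gr_{-d}M,\dots,\gr_dM$ such that $\gr_iM\simeq\gr_{-i}M$, and such that $\gr_iM$ is a direct summand of $\gr_{i-2}M$ for $i\geq1$. In particular the Loewy length of $M$ is at most $2\max_\lambda[M:L(\lambda)]-1$.
\end{cor}

\begin{proof}
The isomorphism $N^i:\gr_iM\to\gr_{-i}M$ shows that $N$ is injective on $\gr_iM$ for $i\geq1$. The embedding splits by theorem \ref{thm:layers}. A constituent of $\gr_dM$ occurs in each of the $d+1$ layers $\gr_dM,\gr_{d-2}M,\dots,\gr_{-d}M$.
\end{proof}

\section{Singly atypical summands}\label{sec:singly}

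\textit{The block.} Let $\Gamma$ be a block of atypicality one. Its highest weights differ only in the position of the single $\vee$. We number them $\nu_j$, $j\in\Z$, so that $\nu_{j+1}$ arises from $\nu_j$ by moving the $\vee$ to the nearest $\wedge$ on its right. By \cite{BS4} there are exact sequences
\begin{gather}
0\to L(\nu_{j-1})\to K(\nu_j)\to L(\nu_j)\to0,\label{eq:kac}\\
0\to K(\nu_{j+1})\to P(\nu_j)\to K(\nu_j)\to0.\label{eq:proj}
\end{gather}
By \cite[Lemma 8.1]{Hei}, $\Gamma$ contains exactly one irreducible mixed tensor. We normalise the numbering so that it is $L(\nu_0)$.

\textit{The Duflo--Serganova functor.} Put $x=E_{m+1,m}$ and $DS(M)=\ker x/\im x$. This is a representation of the subgroup $GL(m-1|n-1)$ belonging to the indices other than $m$ and $m+1$, and $DS$ is a tensor functor \cite{DS,Se2}. The eigenvalues of $E_{mm}$ define a $\Z$-grading on $M$ for which $x$ has degree $-1$. Hence $DS(M)=\bigoplus_jDS^j(M)$ is graded, compatibly with tensor products, and short exact sequences give long exact sequences. See \cite{HW1} for this grading and for the values of $DS$ on irreducible modules.

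If $M$ lies in one block, every composition factor of $DS(M)$ has its $\times$'s and $\circ$'s at the same vertices as that block \cite{DS,Se2}. Let $L_\Gamma$ be the typical irreducible $GL(m-1|n-1)$-module with the $\times$'s and $\circ$'s of $\Gamma$. Then $DS(L(\nu_0))\simeq L_\Gamma$ by \cite[Section 7 and Lemma 8.1]{Hei}. In this section modules for $GL(m-1|n-1)$ are taken up to parity shift.

\begin{lem}\label{lem:ds}
$DS(P(\nu_j))=0$, and $DS(L(\nu_j))$ is $L_\Gamma$ placed in degree $j$.
\end{lem}

\begin{proof}
A Kac module is free over $\kk[x]/(x^2)$, so $DS$ kills it. By \eqref{eq:proj} it also kills $P(\nu_j)$. The modules $DS(V)$ and $DS(V^\vee)$ are concentrated in degree $0$, hence so is the image of every mixed tensor. This settles the case $j=0$. The long exact sequence of \eqref{eq:kac} gives $DS^l(L(\nu_j))\simeq DS^{l-1}(L(\nu_{j-1}))$, and the other cases follow.
\end{proof}

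\begin{thm}\label{thm:singly}
Let $M=L_1\otimes\dots\otimes L_p$ with all $L_i$ irreducible. Put $c_j=[M:L(\nu_j)]$ and
\[ a_j=\sum_{j_1+\dots+j_p=j}\bigl[DS^{j_1}(L_1)\otimes\dots\otimes DS^{j_p}(L_p):L_\Gamma\bigr]. \]
Then the component of $M$ in the block $\Gamma$ is
\[ \bigoplus_{j\in\Z}L(\nu_j)^{\oplus a_j}\oplus\bigoplus_{j\in\Z}P(\nu_j)^{\oplus b_j},\qquad\text{where}\quad \sum_jb_jz^j=\frac{z}{(1+z)^2}\sum_j(c_j-a_j)z^j . \]
\end{thm}

\begin{proof}
By theorem \ref{thm:projective} an indecomposable summand in $\Gamma$ has $d=0$ or $d=1$, and it is irreducible or projective accordingly. So the component has the stated shape for some multiplicities $a'_j$ and $b'_j$. No other block contributes a factor $L_\Gamma$ to $DS(M)$. Lemma \ref{lem:ds} thus gives $a'_j=[DS^j(M):L_\Gamma]=a_j$. By \eqref{eq:kac} and \eqref{eq:proj} we have $c_j=a_j+b'_{j-1}+2b'_j+b'_{j+1}$, which is the formula for the $b_j$.
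\end{proof}

The numbers $c_j$ and $a_j$ depend only on the characters of the $L_i$ and of the $DS^l(L_i)$. So no knowledge of the module structure of the tensor product is needed to evaluate the formula.

\section{The orthosymplectic case}\label{sec:osp}

We prove theorem \ref{thm:intro-osp}. Let $G=OSp(m|2n)$, with even part $O(m)\times Sp(2n)$, and let $\g=\mathfrak{osp}(m|2n)$. Let $\calR$ be the category of finite dimensional representations on which $\mathrm{diag}(1_m,-1_{2n})$ acts as the parity operator. The elements $\Omega$ and $C$ are defined by the form $\frac12\str(xy)$. Then $\Omega$ acts on $V\otimes V$ as the flip minus the contraction. Since $V\simeq V^\vee$, the modules $V^{r,s}$ are replaced by the $V^{\otimes r}$.

Fact (R1) holds by \cite{Se1,Kac}. Fact (R2) holds with Brauer diagrams \cite[Theorem 5.6]{LZ}, and (R3) holds by \cite[Section 7]{CH}. Equation \eqref{eq:ward} and section \ref{sec:kz} need no change. The proofs of theorems \ref{thm:layers} and \ref{thm:loewy} depend on the group at five further points, which we go through.

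Let $T$ be the diagonal torus, and let $\mathfrak b=\operatorname{Lie}T\oplus\mathfrak n^+$ be the Borel subalgebra for the order $\delta_1>\dots>\delta_n>\epsilon_1>\dots>\epsilon_{\lfloor m/2\rfloor}>0$. Let $\sigma\in O(m)$ be $-1_m$ if $m$ is odd. If $m$ is even, let $\sigma$ interchange the two basis vectors of weights $\pm\epsilon_{m/2}$ and fix the others. Then $G=G^0\rtimes\langle\sigma\rangle$, and $\sigma$ normalises $T$ and $\mathfrak b$.

\textit{(a) Self-extensions (lemma \ref{lem:ext}).} Let $0\to L\to E\to L\to0$ be exact, with $L$ irreducible. By Clifford theory the highest weights of the $\g$-constituents of $L$ are of the form $\lambda$ and $\sigma\lambda$. They are equal or incomparable, because $\sigma$ is an involution which preserves the order. Hence the sum $E^{top}$ of the corresponding weight spaces of $E$ is killed by $\mathfrak n^+$. Choose a complement $E'$ of $L\cap E^{top}$ in $E^{top}$ which is stable under the reductive group $T\rtimes\langle\sigma\rangle$. The $G$-submodule $U(\mathfrak n^-)E'$ meets $E^{top}$ in $E'$ only. So it is a complement to $L$.

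\textit{(b) The module $P$.} The proof of lemma \ref{lem:end} needs a projective $P\in\calR$ which is irreducible as a $\g$-module. Let $v_i\in V$ have weight $\delta_i$, and let $v\in V^{\otimes n}$ be the ordinary antisymmetrisation of $v_1\otimes\dots\otimes v_n$. The vector $v^{\otimes a}$ is a $\sigma$-fixed highest weight vector of weight $a(\delta_1+\dots+\delta_n)$. Let $P$ be the irreducible quotient of the $\g$-module it generates. This is an object of $\calR$. For large $a$ the weight is typical, so $P$ is projective for $G^0$ and hence for $G$.

\textit{(c) Invariants (lemma \ref{lem:end}).} Now $\g\simeq\Lambda^2V$ is a direct summand of $V\otimes V$. So the invariants are again spanned by images of matchings, and the same description by open and closed chains applies. Reversing the direction in which a chain passes through a copy of $\g$ only changes the sign. Hence lemma \ref{lem:end} holds as stated, with $X=V^{\otimes r}$.

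\textit{(d) Generators.} Instead of \eqref{eq:generated}, the algebra $\End(V^{\otimes r})$ is generated by the $\Omega_{ij}$ together with the symmetric group $\Sigma$ permuting the factors. In lemma \ref{lem:start} and proposition \ref{prop:detect} the group $\Sigma$ acts on $H$ and normalises the algebra $B$ generated by the KZ operators. It suffices to observe that $H$ is semisimple over $B$ if and only if it is semisimple over the algebra $B\Sigma$. Indeed, $\rad(B)\Sigma$ is a nilpotent ideal of $B\Sigma$, which gives one implication. For the other, average over $\Sigma$ a $B$-linear projection onto a given $B\Sigma$-submodule.

\textit{(e) The choice of $Q$ (proposition \ref{prop:detect}).} The scalar matrices are replaced by the central element $-1\in G$, which acts on $V^{\otimes r}$ by $(-1)^r$. It determines the parity of those $r$ for which $\Hom(V^{\otimes r},P\otimes L)\neq0$. Since $V^{\otimes r}$ is a quotient of $V^{\otimes(r+2)}$, a single $r$ again works for both $L$ and $L'$.

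With these changes the proofs of lemma \ref{lem:lower} and of theorems \ref{thm:layers} and \ref{thm:loewy} apply to $OSp(m|2n)$. \qed

\section{Examples and remarks}

\begin{example}
Theorem \ref{thm:main} is a property of tensor products and fails for general modules. On an atypical Kac module $C$ acts by a scalar, but the module is not semisimple. More generally, any module with $N=0$ which is not semisimple, and any module of even Loewy length, cannot be a direct summand of a tensor product of irreducible modules.
\end{example}

\begin{example}\label{ex:gl22}
Let $G=GL(2|2)$ and $S^i=L(i,0\,|\,0,-i)$. For $i>j\geq1$ the maximal atypical component $M$ of $S^i\otimes S^j$ is indecomposable of Loewy length $3$, and its socle is reducible \cite{HW2}. So $M$ is not a Berezin twist of a mixed tensor. Theorem \ref{thm:loewy} shows that $d(M)=1$: the Casimir operator has Jordan blocks of size two on $M$, and no larger ones.
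\end{example}

\begin{remark}
For a mixed tensor, $d(M)$ can be read off from a cap diagram, and the module is rigid \cite{Hei}. For a general summand we compute $d(M)$ from the Casimir operator. We do not have a diagrammatic rule for it, and we do not prove that the radical and socle filtrations agree with $W$. In blocks of atypicality at least two, the multiplicities of the individual indecomposable summands also remain open.
\end{remark}

\end{document}
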